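\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{{\rm id}}
\newcommand{\Aut}{{\rm Aut}^+}
\newcommand{\rot}{{\rm rot}}
\newcommand{\co}{\mathsf{c}}

\title{The Lifting Property for Quantum Automorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

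\begin{document}

\begin{abstract}
We prove that the full C*-algebra of the quantum automorphism group of any finite dimensional C*-algebra with a faithful state has the lifting property. This covers the quantum permutation groups $S_N^+$. It implies the lifting property for all the universal quantum groups $O_F^+$ and $U_F^+$ and for the quantum reflection groups. As a consequence, an almost magic unitary is close to a corner of a magic unitary, with an error that does not depend on the dimension. The proof attaches an explicit linear map to an approximate representation and shows that it is completely positive, using a second order estimate on Jones--Wenzl projections.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $A$ and $B$ be unital C*-algebras with $B$ finite dimensional. Among the quantum homomorphisms from $A$ to $B$, that is, the unital $*$-homomorphisms $A\to B\ot C$, there is a universal one. Its coefficient algebra is written $\U(A,B)$. Fima, Mandal and Patri \cite{FMP} proved that $\U(A,B)$ has the lifting property (LP) exactly when $A$ does. In particular the quantum semigroup $\U(B,B)$ has LP. They also showed that $\U(B,B)$ is a quantum group only when $B=\C$.

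\vspace{0.2cm}

\noindent To get a quantum group one fixes a faithful state $\psi$ on $B$ and asks that the quantum homomorphism be unitary on ${\rm L}^2(B,\psi)$. The resulting quotient of $\U(B,B)$ is the full C*-algebra of Wang's quantum automorphism group $\Aut(B,\psi)$ \cite{Wa98}. For example, $\U(\C^N,\C^N)$ is generated by an $N\times N$ matrix of projections whose rows are partitions of unity. In its quotient $C(S_N^+)$ the columns are partitions of unity as well, and the matrix is called a \emph{magic unitary}. The proof of LP in \cite{FMP} rests on a free product decomposition, and the column relations destroy that decomposition. This paper shows that LP holds nevertheless.

\vspace{0.2cm}

\noindent Separable nuclear C*-algebras \cite{CE76} and $C^*(\mathbb F_\infty)$ \cite{Ki94} have LP. The property passes to full free products \cite{Bo97}, also with amalgamation over a finite dimensional algebra \cite{ES24}. Fournier-Facio and Willett \cite{FW26} obtained the local lifting property (LLP) for several classes of discrete groups. On the other hand, LLP fails for many groups with relative property (T) \cite{ISW20}. Roydor \cite{Ro26}, Ioana \cite{Io26} and Ma \cite{Ma26} recently showed that it fails for $\mathbb F_2\times\mathbb F_2$, so the Haagerup property is not enough. To our knowledge, neither LP nor LLP was known for $S_N^+$ with $N\geq5$, or for $O_N^+$ and $U_N^+$ with $N\geq3$. The dilation argument used for free groups is not available here, because a magic square of positive operators need not dilate to a magic unitary \cite{DDN20}.

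\vspace{0.2cm}

\noindent Our main result is the following.

\begin{theoremA}\label{ThmA}
Let $B$ be a finite dimensional C*-algebra and $\psi$ a faithful state on $B$. Then $C(\Aut(B,\psi))$ has LP. In particular $C(S_N^+)$ has LP for every $N$.
\end{theoremA}

\noindent Equivalently, the surjection $\U(B,B)\to C(\Aut(B,\psi))$ has a ucp section. From Theorem \ref{ThmA} we deduce LP for the universal quantum groups of Van Daele and Wang \cite{VW96} and for Bichon's free wreath products \cite{Bi04}.

\begin{theoremA}\label{ThmB}
Let $N\geq2$ and $F\in{\rm GL}_N(\C)$.
\begin{enumerate}
\item $C(U_F^+)$ has LP.
\item If $F\overline F=\pm1$, then $C(O_F^+)$ has LP.
\item If $\mathbb H$ is a compact quantum group and $C(\mathbb H)$ is separable with LP, then $C(\mathbb H\wr_*S_N^+)$ has LP. This applies to the quantum reflection groups $H_N^{s+}$.
\end{enumerate}
\end{theoremA}

\noindent By Arveson's theorem \cite{Ar77}, ${\rm Ext}$ is a group for all these algebras. We also obtain a stability theorem, which we state for $S_N^+$.

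\begin{theoremA}\label{ThmC}
For all $N$ and $\epsilon>0$ there is $\eta>0$ with the following property. Let $C$ be a unital C*-algebra and let $p_{ij}\in C$ be projections such that
$$\Big\Vert\sum_kp_{ik}-1\Big\Vert\leq\eta\quad\text{and}\quad\Big\Vert\sum_kp_{kj}-1\Big\Vert\leq\eta\qquad(1\leq i,j\leq N).$$
Then there is a ucp map $\Psi:C(S_N^+)\to C$ with $\Vert\Psi(u_{ij})-p_{ij}\Vert\leq\epsilon$ for all $i,j$. The same holds when the norm is replaced throughout by the $2$-norm of a tracial state on $C$.
\end{theoremA}

\noindent By Stinespring's theorem, $(p_{ij})$ is then close to a corner of a genuine magic unitary.

\vspace{0.2cm}

\noindent Here is the idea of the proof. The irreducible representations $u^n$ of $\Aut(B,\psi)$ are cut out of the tensor powers of the fundamental representation $u$ by Jones--Wenzl projections $P_{2n}$. Given a matrix $v$ of operators, which need not satisfy the relations of $u$, we define a linear map by
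$$(\id\ot\Phi_v)(u^n)=\frac{1}{\dim_q u^n}\,P_{2n}\,v^{\ot n}\,P_{2n}.$$
In the third section we show that a suitable second difference of the kernel $\Phi_v(x^*y)$ is a bounded operator, whose positivity can be tested on finitely many $u^n$. In the fourth section we invert this operator explicitly when $v=\theta u$, and find that it is bounded below. Hence $\Phi_v$ remains completely positive when $v$ satisfies the relations of $\theta u$ only approximately. Both steps work for $\theta$ up to the exact threshold at which the counit can be recovered. The fifth section deduces the three theorems.

\vspace{0.2cm}

\noindent The model for $\Phi_v$ is Haagerup's function $r^{|g|}$ on a free group \cite{Ha79}, multiplied by a representation. For scalar $v$, the maps $\Phi_v$ are averages of the central states of Brannan \cite{Br12,Br13} and of De Commer, Freslon and Yamashita \cite{DFY14}. The splitting of the kernel by the number of cancelled strands is the one used by Vergnioux for rapid decay \cite{Ve07}. First order estimates like Lemma \ref{LemJW}(1) go back to Vaes and Vergnioux \cite{VV07}.

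\subsection{Notations}
C*-algebras are unital, and those whose lifting property is discussed are separable. For a compact quantum group $\G$, $C(\G)$ is the \emph{full} C*-algebra, with comultiplication $\Delta$, counit $\varepsilon$ and Haar state $h$. Inner products are linear in the second variable, and $0\in\N$. For $Z\in\Lcal(V_1)\ot C$ and $Z'\in\Lcal(V_2)\ot C$ we write $Z\ot Z'$ for $Z_{13}Z'_{23}$. This defines $v^{\ot n}$, with $v^{\ot0}=1$. The symbol $\lesssim$ means an inequality up to a constant depending only on the parameter $\delta$ introduced below.

\section{Preliminaries}

\subsection{The lifting property}
A C*-algebra $A$ has LP if every ucp map from $A$ to a quotient $C/I$ lifts to a ucp map $A\to C$. We use the following facts; see \cite[Chapter 13 and Appendix C]{BO08} for the first two.
\begin{itemize}
\item[(L1)] Separable nuclear C*-algebras and $C^*(\mathbb F_\infty)$ have LP. The property passes to matrix algebras and to finite direct sums. If $\id_A$ factors by ucp maps through an algebra with LP, then $A$ has LP.
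\item[(L2)] A ucp map with a completely positive lift has a ucp lift. For separable $A$, the liftable ucp maps $A\to C/I$ form a point-norm closed set \cite{Ar77}.
\item[(L3)] If $A_1,A_2$ are separable with LP and $D$ is a common finite dimensional subalgebra, then $A_1*_DA_2$ has LP \cite{Bo97,ES24}.
\end{itemize}

\subsection{Temperley--Lieb estimates}
Fix $\delta=q+q^{-1}>2$ with $0<q<1$, and put
$$[k]=\frac{q^{-k}-q^k}{q^{-1}-q},\qquad d_k=[k+1],\qquad\gamma_k=\frac{[k]}{[k+1]}.$$
Then $q^{-k}\leq d_k\lesssim q^{-k}$, $[k-l]/[k]\leq q^l$ and $\gamma_k+\gamma_{k+1}^{-1}=\delta$.

We work in the Temperley--Lieb C*-category with loop value $\delta$. Write $1_k$ for the identity on $k$ strands and $\cup_c:0\to2c$ for $c$ nested cups. Write $\kappa_l$ for the cap joining strands $l$ and $l+1$, so that $\Vert\kappa_l\Vert^2=\delta$. The Jones--Wenzl projection $P_k$ is killed by every cap. It is dominated by each $1_\alpha\ot P_{k-\alpha-\beta}\ot1_\beta$, and
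\begin{equation}\label{EqCup}
(P_k\ot1_k)\cup_k=(1_k\ot P_k)\cup_k,\qquad\Vert(P_k\ot1_k)\cup_k\Vert^2=d_k.
\end{equation}
We need three standard formulas \cite{KL94,FK97}, and their mirror images. The first two are Wenzl's recursion and its expanded form:
\begin{align}
P_k\ot1-P_{k+1}&=\gamma_k(P_k\ot1)\kappa_k^*\kappa_k(P_k\ot1),\label{EqWenzl}\\
P_{k-1}\ot1-P_k&=\sum_{l=1}^{k-1}(-1)^{k-l+1}\frac{[l]}{[k]}(P_{k-1}\ot1)\kappa_{k-1}^*\kappa_l.\label{EqClasp}
\end{align}
The third is the fusion formula. For $p,p'\in\N$,
\begin{equation}\label{EqFusion}
P_p\ot P_{p'}=\sum_{c=0}^{\min(p,p')}\frac{d_{a+b}}{\Theta(a,b,c)}\,W_cW_c^*,\qquad W_c=(P_p\ot P_{p'})(1_a\ot\cup_c\ot1_b)P_{a+b}.
\end{equation}
Here $a=p-c$, $b=p'-c$ and, with $\pi_n=\prod_{i=1}^n(1-q^{2i})$,
$$\Theta(a,b,c)=\frac{[a]![b]![c]![a+b+c+1]!}{[a+b]![a+c]![b+c]!}=\frac{q^{-(a+b+c)}}{1-q^2}\cdot\frac{\pi_a\pi_b\pi_c\pi_{a+b+c+1}}{\pi_{a+b}\pi_{a+c}\pi_{b+c}}.$$

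\begin{lemma}\label{LemJW}
The following holds.
\begin{enumerate}
\item For $k\geq1$ and $0\leq a\leq k$, one has $\Vert(1\ot P_{k-1}-P_k)(P_a\ot1_{k-a})\Vert\lesssim q^a$. The mirror estimate also holds.
\item For $a,b\geq1$ and $k=a+b$,
$$\big\Vert(P_k-P_{k-1}\ot1-1\ot P_{k-1}+1\ot P_{k-2}\ot1)(P_a\ot P_b)\big\Vert\lesssim q^{a+b}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$. In the mirror image of \eqref{EqClasp}, the term ending with $\kappa_l$ has norm at most $\delta[k-l]/[k]\leq\delta q^l$. It vanishes on $P_a\ot1_{k-a}$ when $l<a$. Sum over $l\geq a$.

\vspace{0.2cm}

\noindent$(2)$. Let $R=P_a\ot P_b$ and $X=\kappa_{k-1}^*\kappa_aR$. Since $\kappa_lR=0$ for $l\neq a$, formula \eqref{EqClasp}, applied to all the strands and then to the last $k-1$ strands, gives
\begin{align*}
(P_{k-1}\ot1-P_k)R&=(-1)^{b+1}\tfrac{[a]}{[k]}\,(P_{k-1}\ot1)X,\\
(1\ot P_{k-2}\ot1-1\ot P_{k-1})R&=(-1)^{b+1}\tfrac{[a-1]}{[k-1]}\,(1\ot P_{k-2}\ot1)X.
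\end{align*}
We must estimate the difference of these two lines. The two scalars are at most $q^b$, and they differ by $[b]/([k][k-1])\lesssim q^k$. Moreover $X=(P_{a-1}\ot1_{b+1})X$. So $(1)$ gives $\Vert(P_{k-1}\ot1-1\ot P_{k-2}\ot1)X\Vert\lesssim q^a$, and the estimate follows.
\end{proof}

\noindent Consider a family $x=(x_{\alpha\beta})_{\alpha,\beta\in\{0,2\}}$ of operators depending on parameters $a,b,c\in\N$. By convention $x_{\alpha\beta}=0$ if $\alpha>a$ or $\beta>b$. Put $\partial x=x_{00}-x_{20}-x_{02}+x_{22}$. We call $x$ \emph{regular} if
$$\Vert x_{00}\Vert\lesssim1,\qquad\Vert x_{20}-x_{00}\Vert\lesssim q^a,\qquad\Vert x_{02}-x_{00}\Vert\lesssim q^b,\qquad\Vert\partial x\Vert\lesssim q^{a+b}.$$
When $a\leq1$ the second and fourth conditions follow from the other two, and symmetrically when $b\leq1$. By the Leibniz rule for differences, an entrywise product of a bounded number of regular families is regular.

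\begin{lemma}\label{LemRegular}
The families
$$F_{\alpha\beta}=(1_\alpha\ot P_{a+b-\alpha-\beta}\ot1_\beta)(P_a\ot P_b),\qquad w_{\alpha\beta}=\frac{d_{a+c-\alpha}\,d_{b+c-\beta}}{d_{a+c}\,d_{b+c}}\cdot\frac{q^{-(a+b+c)}}{\Theta(a-\alpha,b-\beta,c)}$$
are regular. For fixed $a,b$, each $w_{\alpha\beta}$ converges as $c\to\infty$.
\end{lemma}

\begin{proof}
Define $F_{\alpha\beta}$ by the same formula for $\alpha,\beta\in\{0,1,2\}$. Then $F_{20}-F_{00}$ and $F_{02}-F_{00}$ are each a sum of two differences of step one, to which Lemma \ref{LemJW}(1) applies. If $a,b\geq2$, then $\partial F$ is a sum of four mixed differences of step one, based at $(\alpha,\beta)\in\{0,1\}^2$. Lemma \ref{LemJW}(2) applies to each of them, because $P_a\ot P_b\leq1_\alpha\ot P_{a-\alpha}\ot P_{b-\beta}\ot1_\beta$. Hence $F$ is regular.

In $w_{\alpha\beta}$ the powers of $q$ cancel, leaving
$$w_{\alpha\beta}=\frac{(1-q^2)\pi_{a+c}\pi_{b+c}}{\pi_c\pi_{a+c+1}\pi_{b+c+1}}\cdot\frac{\pi_{a+c+1-\alpha}}{\pi_{a-\alpha}}\cdot\frac{\pi_{b+c+1-\beta}}{\pi_{b-\beta}}\cdot\frac{\pi_{a+b-\alpha-\beta}}{\pi_{a+b+c+1-\alpha-\beta}}.$$
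We have $\pi_\infty=\lim\pi_n>0$ and $\vert\pi_n^{\pm1}-\pi_\infty^{\pm1}\vert\lesssim q^{2n}$. So each factor is regular and converges as $c\to\infty$.
\end{proof}

\subsection{Quantum automorphism groups}\label{SecAut}
Let $V={\rm L}^2(B,\psi)$, with multiplication $\mu:V\ot V\to V$ and unit $\nu:\C\to V$. Write $\G=\Aut(B,\psi)$. Then $C(\G)$ is the universal C*-algebra generated by the coefficients of a unitary $u\in\Lcal(V)\ot C(\G)$ such that $u\mu=\mu u^{\ot2}$ and $u\nu=\nu$. Let $\A$ be the $*$-algebra generated by these coefficients. The state $\psi$ is a \emph{$\delta$-form} if $\mu\mu^*=\delta^2$.

\emph{Until the proof of Theorem \ref{ThmA}, we assume that $\psi$ is a $\delta$-form with $\delta>2$.} By Banica's theorem \cite{Ba99,Ba02}, the intertwiners from $u^{\ot m}$ to $u^{\ot n}$ are then the Temperley--Lieb morphisms from $2m$ to $2n$ strands. Each copy of $V$ accounts for two strands, with $\nu=\delta^{-1/2}\cup_1$ and $\mu=\delta^{1/2}\kappa_2$. We let diagrams with an even number of strands act on the spaces $V^{\ot n}$ in this way. The representations $u^n=P_{2n}u^{\ot n}P_{2n}$, $n\in\N$, form a complete list of irreducible representations of $\G$.

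Put $t_n=\cup_{2n}\in V^{\ot n}\ot V^{\ot n}$. For \emph{every} $k\in\N$, let $\E_k\subset V^{\ot k}$ be the range of $P_k\ot P_k$. By the Peter--Weyl theorem, the formula
$$\co(\xi)=t_n^*(u^{\ot n}\ot1_{2n})\xi\qquad(\xi\in\E_{2n})$$
defines a linear bijection from the algebraic direct sum $\bigoplus_n\E_{2n}$ onto $\A$. We identify the two spaces and call $\E_{2n}$ the \emph{level} $n$.

An element $v\in\Lcal(V)\ot C$ is \emph{real} if the corresponding linear map $B\to B\ot C$ preserves the involution. Since $t_1=\sum_ib_i\ot b_i^*$ for any orthonormal basis $(b_i)$ of $V$, this means $(v^*\ot1_2)t_1=(1_2\ot v)t_1$. It implies
\begin{equation}\label{EqReal}
\big((v^{\ot n})^*\ot1_{2n}\big)t_n=(1_{2n}\ot v^{\ot n})t_n\qquad(n\in\N).
\end{equation}
The unitary $u$ is real. A real element over a quotient $C/I$ has a real lift: lift the images of a self-adjoint basis of $B$ to self-adjoint elements.

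For $Z\in\Lcal(V^{\ot m}\ot V^{\ot n})\ot C$, define $\rot(Z)\in\Lcal(V^{\ot2n},V^{\ot2m})\ot C$ by
$$\rot(Z)=(1_{4m}\ot t_n^*)(1_{2m}\ot Z\ot1_{2n})(t_m\ot1_{4n}).$$
Finally, let $\tau_v=1\ot t_1^*(v\ot1_2)\ot1$ be the operator that contracts the two central factors of $V^{\ot2n}$ against $v$.

\begin{lemma}\label{LemRot}
The following holds.
\begin{enumerate}
\item $\co(\xi)^*\co(\xi')=\xi^*\rot(u^{\ot m}\ot u^{\ot n})\xi'$ for $\xi\in\E_{2m}$ and $\xi'\in\E_{2n}$.
\item With $P=P_{2m}\ot P_{2n}$, one has $\rot(PZP)=(P_{2m}\ot P_{2m})\rot(Z)(P_{2n}\ot P_{2n})$ and
$$\Vert\rot(PZP)\Vert\leq(d_{2m}d_{2n})^{1/2}\Vert Z\Vert.$$
\item $\rot\big((1_{2m}\ot t_\ell\ot1_{2n})Z(1_{2m}\ot t_\ell^*\ot1_{2n})\big)=1_{2\ell}\ot\rot(Z)\ot1_{2\ell}$.
\item If $v$ is real, then $\rot(Z\ot v)=\rot(Z)\tau_v$ and $\rot(v\ot Z)=\tau_v^*\rot(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
One has $\rot(Z_1\ot Z_2)=(1_{2m}\ot Z_1)t_m\,t_n^*(Z_2\ot1_{2n})$. Together with \eqref{EqReal}, this gives $(1)$ and $(4)$. Assertion $(2)$ follows from \eqref{EqCup}, and $(3)$ from the zigzag relations.
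\end{proof}

\section{The kernel of an approximate representation}

\noindent In this section $C\subset\Lcal(H)$ is any C*-algebra and $v\in\Lcal(V)\ot C$ is real.

\begin{definition}
Let $\Phi_v:\A\to C$ be the unital linear map such that
$$(\id\ot\Phi_v)(u^n)=d_{2n}^{-1}\,P_{2n}v^{\ot n}P_{2n}\qquad(n\in\N).$$
Let $K_v$ be the sesquilinear form on $\A\odot H$ given by $K_v(x\ot\zeta,y\ot\zeta')=\langle\zeta,\Phi_v(x^*y)\zeta'\rangle$.
\end{definition}

\noindent By \eqref{EqCup} and \eqref{EqReal}, $\Phi_v$ preserves the involution, so $K_v$ is hermitian. If $K_v\geq0$, then $\Phi_v$ extends to a ucp map $C(\G)\to C$. Indeed, $\A$ acts on the associated pre-Hilbert space, and it acts boundedly because it is generated by the coefficients of a unitary.

Let $\xi\in\E_{2m}\ot H$ and $\xi'\in\E_{2n}\ot H$. For $0\leq c\leq2\min(m,n)$, put $a=2m-c$, $b=2n-c$ and $U_c=1_a\ot\cup_c\ot1_b$. By \eqref{EqFusion} and Lemma \ref{LemRot}(1),(2),
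\begin{equation}\label{EqKernel}
K_v(\xi,\xi')=\sum_c\frac{1}{\Theta(a,b,c)}\Big\langle\xi,\rot\big(U_cP_{a+b}\,v^{\ot(a+b)/2}\,P_{a+b}U_c^*\big)\xi'\Big\rangle.
\end{equation}
For $v=0$ we have $\Phi_0=h$, and only the term $a=b=0$ remains. Thus the norm of ${\rm L}^2(\G)\ot H$ on $\E_{2n}\ot H$ is $d_{2n}^{-1/2}\Vert\xi\Vert$. Bounds on forms will always refer to this norm.

\subsection{The second difference}
Define $L_v$ on $\A\odot H$ by $L_v=0$ on level $0$ and $L_v=\frac{d_{2n-2}}{d_{2n}}\tau_v$ on level $n\geq1$. It lowers the level by one, so $1-L_v$ is a bijection of $\A\odot H$. Put
$$N_v(\xi,\xi')=K_v\big((1-L_v)\xi,(1-L_v)\xi'\big).$$
Then $K_v\geq0$ if and only if $N_v\geq0$. The form $K_v$ is unbounded in general, but $N_v$ is bounded and almost local.

\begin{proposition}\label{PropDifference}
Let $\frac12\leq r<1$ and suppose $\Vert v\Vert\leq rq^{-2}$. There are operators $G^\ell_{ij}:V^{\ot2j}\ot H\to V^{\ot2i}\ot H$, for $i,j,\ell\in\N$, such that
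$$N_v(\xi,\xi')=(d_{2m}d_{2n})^{-1/2}\sum_{\ell=0}^{\min(m,n)}\big\langle\xi,(1_{2\ell}\ot G^\ell_{m-\ell,n-\ell}\ot1_{2\ell})\xi'\big\rangle$$
for all $\xi\in\E_{2m}\ot H$ and $\xi'\in\E_{2n}\ot H$. They have the following properties.
\begin{enumerate}
\item $\Vert G^\ell_{ij}\Vert\lesssim r^{i+j}$.
\item For fixed $i,j$, the operators $G^\ell_{ij}$ converge in norm as $\ell\to\infty$, uniformly in $C$ and $v$.
\item $G^\ell_{ij}$ is a sum of two homogeneous polynomials in the coefficients of $v$, of degrees $i+j$ and $i+j-1$. Each of them satisfies the bound in $(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Expand $N_v(\xi,\xi')$ into four values of $K_v$ and apply \eqref{EqKernel} to each. Replacing $\xi'$ by $L_v\xi'$ changes $b$ to $b-2$ in the term of index $c$, and this term disappears if $b<2$. By Lemma \ref{LemRot}(4), it also tensors the argument of $\rot$ by $v$ on the right and multiplies the term by $d_{2n-2}/d_{2n}$. The same holds for $\xi$ on the left. By Lemma \ref{LemRot}(2) we may replace $U_c$ by $(P_{2m}\ot P_{2n})U_c$, which absorbs $P_a\ot P_b$ on its right. Collecting the four terms with the same $c$, and using the notation of Lemma \ref{LemRegular}, we obtain
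$$N_v(\xi,\xi')=\sum_cq^{a+b+c}\big\langle\xi,\rot(U_cZ_{a,b,c}U_c^*)\xi'\big\rangle,\qquad Z_{a,b,c}=\partial\big(w\,F^*\,v^{\ot(a+b)/2}\,F\big).$$
Lemma \ref{LemRegular} and the Leibniz rule give
$$\Vert Z_{a,b,c}\Vert\lesssim q^{a+b}\Vert v\Vert^{(a+b)/2}.$$

Write $c=2\ell+e$ with $e\in\{0,1\}$, and put $i=m-\ell$, $j=n-\ell$. Then $a=2i-e$ and $b=2j-e$. Let $\Omega=(P_{2i}\ot P_{2j})(1_a\ot\cup_e\ot1_b)$, so that
$$(P_{2m}\ot P_{2n})U_c=(P_{2m}\ot P_{2n})(1_{2i}\ot t_\ell\ot1_{2j})\Omega.$$
By Lemma \ref{LemRot}(2),(3), the formula in the statement holds with
$$G^\ell_{ij}=\sum_e(d_{2m}d_{2n})^{1/2}q^{a+b+c}\,\rot(\Omega Z_{a,b,c}\Omega^*),$$
where $e=1$ occurs only if $i,j\geq1$.

The scalar factor is $\lesssim q^{(a+b)/2}$. By Lemma \ref{LemRot}(2), the norm of $\rot(\Omega Z_{a,b,c}\Omega^*)$ is $\lesssim q^{-(a+b)/2}\Vert Z_{a,b,c}\Vert$. So each of the two terms has norm
$$\lesssim(q^2\Vert v\Vert)^{(a+b)/2}\leq r^{i+j-e}\leq2r^{i+j}.$$
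This proves $(1)$ and $(3)$. For fixed $i,j,e$, only the scalars $(d_{2m}d_{2n})^{1/2}q^{a+b+c}$ and $w_{\alpha\beta}$ depend on $\ell$. They converge, which proves $(2)$.
\end{proof}

\noindent For fixed $(i,j)$, the operators $1_{2\ell}\ot G^\ell_{ij}\ot1_{2\ell}$ have orthogonal domains and orthogonal ranges as $\ell$ varies. Together they define an operator $N^{ij}$ on ${\rm L}^2(\G)\ot H$ of norm $\lesssim r^{i+j}$, which shifts the level by $i-j$. Thus $N_v=\sum_{i,j}N^{ij}$ is a bounded self-adjoint operator.

\subsection{Reduction to finitely many levels}

\begin{proposition}\label{PropLocal}
For all $\frac12\leq r<1$ and $c_0>0$ there is $n_0$ with the following property. Let $C$ be any C*-algebra and let $v\in\Lcal(V)\ot C$ be real with $\Vert v\Vert\leq rq^{-2}$. If $N_v\geq c_0$ on the sum of the levels $n\leq n_0$, then $\Phi_v$ extends to a ucp map on $C(\G)$.
\end{proposition}

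\begin{proof}
Let $\eta=c_0/4$. All the choices below are independent of $C$ and $v$. By Proposition \ref{PropDifference}(1), there is $M$ such that $N'={\rm Re}\sum_{i,j\leq M}N^{ij}$ satisfies $\Vert N_v-N'\Vert\leq\eta$.

For $T\geq M+1$ and $s\in\mathbb Z$, let $p_s$ be the projection onto the levels $s\leq n<s+T$. Then $T^{-1}\sum_sp_s=1$, and
$$T^{-1}\sum_sp_sN^{ij}p_s=\Big(1-\frac{|i-j|}{T}\Big)N^{ij}\qquad(i,j\leq M).$$
Fix $T$ so large that $\Vert N'-T^{-1}\sum_sp_sN'p_s\Vert\leq\eta$. By Proposition \ref{PropDifference}(2), fix $s_0\geq M$ such that
$$\sum_{i,j\leq M}\ \sup_{\ell,\ell'\geq s_0-M}\Vert G^\ell_{ij}-G^{\ell'}_{ij}\Vert\leq\eta.$$
Put $n_0=s_0+T$. For $s\leq s_0$, the hypothesis gives $p_sN'p_s\geq(c_0-\eta)p_s$.

Let $s=s_0+f$ with $f>0$. For $n\geq s$ we have an inclusion
$$\E_{2n}\subset V^{\ot f}\ot\E_{2(n-f)}\ot V^{\ot f}.$$
After rescaling each level, these inclusions form an isometry from the range of $p_s$ into $V^{\ot f}\ot{\rm Ran}(p_{s_0})\ot V^{\ot f}$. The compression of $1\ot p_{s_0}N'p_{s_0}\ot1$ by this isometry is given by the same formula as $p_sN'p_s$, with $G^{\ell-f}_{ij}$ in place of $G^\ell_{ij}$. The two operators therefore differ by at most $\eta$.

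Hence $p_sN'p_s\geq(c_0-2\eta)p_s$ for every $s$. Averaging over $s$ gives $N'\geq c_0-3\eta$, and so $N_v\geq0$.
\end{proof}

\section{Multiples of a representation}

\noindent We now bound $N_v$ from below when $v$ is a scalar multiple of a representation of $u$. For $C=\C$ and $v=\theta\,\id_V$ with $\theta\geq0$, we write $\phi_\theta$, $K_\theta$, $L_\theta$ and $N_\theta$ for $\Phi_v$, $K_v$, $L_v$ and $N_v$.

\subsection{A shift operator}
Give $\E_k$ the inner product $d_k^{-1}\langle\cdot,\cdot\rangle$ and form the Hilbert space $\bigoplus_{k\in\N}\E_k$. Its even part is ${\rm L}^2(\G)$. Define $\lambda=0$ on $\E_0$ and $\lambda=\gamma_k\kappa_k:\E_k\to\E_{k-1}$ for $k\geq1$; here $\kappa_k$ is the central cap. If $\iota$ denotes the insertion of a central cup, then $\lambda^*=(P_{k+1}\ot P_{k+1})\iota$ on $\E_k$. Note that $L_\theta=\theta\lambda^2$. Put
$$\Gamma=1-\lambda^*\lambda,\qquad y=\lambda+\lambda^*,\qquad\chi=\co\text{-image of }t_1,\ \text{ i.e. }\ \chi=t_1^*(u\ot1_2)t_1\in\A.$$
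Let $U_k$ be the Chebyshev polynomials, with $U_0=1$, $U_1(x)=x$ and $xU_k=U_{k+1}+U_{k-1}$.

\begin{lemma}\label{LemShift}
The following holds.
\begin{enumerate}
\item $1-\lambda\lambda^*=\gamma_k\gamma_{k+1}\Gamma$ on $\E_k$.
\item $\Vert\lambda\Vert\leq1$, $0\leq1-\lambda\lambda^*\leq q^2\Gamma$, and $\lambda^p\Gamma\lambda^{*p}\leq q^{2p}\Gamma$ for all $p\in\N$.
\item $U_k(y)1=(P_k\ot P_k)\cup_k$, which is a unit vector of $\E_k$.
\item $y^2x=x\chi$ for all $x\in\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$. On $\E_k$ we have $\lambda\lambda^*=\gamma_{k+1}\kappa_{k+1}(P_{k+1}\ot P_{k+1})\iota$. Expand the left projection by \eqref{EqWenzl} and the right one by its mirror image. The four terms give
$$\lambda\lambda^*=\gamma_{k+1}\big(\delta-2\gamma_k+\gamma_k\lambda^*\lambda\big).$$
Now use $\delta=\gamma_k+\gamma_{k+1}^{-1}$.

\vspace{0.2cm}

\noindent$(2)$. If $\Gamma\geq0$ on $\E_k$, then $\lambda\lambda^*\leq1$ on $\E_k$ by $(1)$, so $\Gamma\geq0$ on $\E_{k+1}$. By induction $\Vert\lambda\Vert\leq1$. The second assertion follows from $\gamma_k\leq q$. For the third, iterate $\lambda\Gamma\lambda^*=\lambda\lambda^*(1-\lambda\lambda^*)\leq q^2\Gamma$.

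\vspace{0.2cm}

\noindent$(3)$. By \eqref{EqCup}, $\lambda^{*k}1=(P_k\ot P_k)\cup_k$ is a unit vector for every $k$. Since $\lambda$ is a contraction, this forces $\lambda\lambda^{*(k+1)}1=\lambda^{*k}1$. So these vectors satisfy the Chebyshev recursion for $y$.

\vspace{0.2cm}

\noindent$(4)$. For a morphism $S$, let $S^\vee$ be its rotation by a half turn. By \eqref{EqWenzl},
$$P_k\ot1=S_+S_+^*+S_-S_-^*,\qquad S_+=P_{k+1},\quad S_-=\gamma_k^{1/2}(P_k\ot1)\kappa_k^*.$$
For $\xi\in\E_k$, the zigzag relation gives $(S_+^*\ot S_+^\vee)\iota\xi=\lambda^*\xi$ and $(S_-^*\ot S_-^\vee)\iota\xi=\lambda\xi$.

Now let $\xi\in\E_{2n}$. Then $\co(\xi)\chi=t_{n+1}^*(u^{\ot(n+1)}\ot1)\iota^2\xi$. Write $P_{2n}\ot1_2=\sum_SSS^*$, where $S$ runs over the four products $(S_\pm\ot1)S_\pm$. Each $S$ is an intertwiner, so it contributes $\co((S^*\ot S^\vee)\iota^2\xi)$. These four contributions add up to $\co(y^2\xi)$.
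\end{proof}

\noindent By Lemma \ref{LemShift}(3), $\phi_\theta(x)=\sum_n\theta^n\langle U_{2n}(y)1,x\rangle$ for $x\in\A$. The operator $y$ is self-adjoint, and $U_{2n}(y)$ is a polynomial in $y^2$. By Lemma \ref{LemShift}(4) it commutes with left multiplication by $\A$. Therefore
\begin{equation}\label{EqGreen}
K_\theta(x,x')=\sum_n\theta^n\langle x,U_{2n}(y)x'\rangle\qquad(x,x'\in\A),
\end{equation}
and the sum is finite.

\subsection{The lower bound}

\begin{proposition}\label{PropFlat}
Let $0\leq\theta<q^{-2}$, let $\pi$ be a representation of $C(\G)$ on $H$, and put $v=\theta(\id\ot\pi)(u)$. Then
$$N_v\geq c(\theta):=\Big(1+\frac{2(\theta+\theta^2)}{(1-\theta q^2)^2}\Big)^{-1}.$$
In particular, $\phi_\theta$ is a state on $C(\G)$.
\end{proposition}

\begin{proof}
We have $\Phi_v=(\phi_\theta\ot\pi)\Delta$. Let $\mathcal W$ be the unitary of ${\rm L}^2(\G)\ot H$ that acts on $\E_{2n}\ot H$ by $(\id\ot\pi)(u)^{\ot n}\ot1_{2n}$. It sends $x\ot\zeta$ to $(\id\ot\pi)\Delta(x)(1\ot\zeta)$. Hence $K_v(\xi,\xi')=(K_\theta\ot1)(\mathcal W\xi,\mathcal W\xi')$. Also $\mathcal WL_v=(L_\theta\ot1)\mathcal W$. So $N_v=\mathcal W^*(N_\theta\ot1)\mathcal W$, and it suffices to treat $N_\theta$.

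First suppose $\theta<1$. Since $\Vert y\Vert\leq2$, the series in \eqref{EqGreen} converges in norm, and the generating function of the $U_{2n}$ gives
$$K_\theta=(1+\theta)M_\theta^{-1},\qquad M_\theta=(1+\theta)^2-\theta y^2.$$
Put $S=1-\theta\lambda^2$, which is invertible. Expanding $y^2$ gives
$$M_\theta=SS^*+\theta\Gamma_1+\theta^2\Gamma_2,\qquad\Gamma_1=2-\lambda\lambda^*-\lambda^*\lambda,\quad\Gamma_2=1-\lambda^2\lambda^{*2}.$$
Since $N_\theta=S^*K_\theta S$, it follows that
\begin{equation}\label{EqInverse}
N_\theta Y_\theta=1+\theta,\qquad\text{where}\quad Y_\theta=1+\theta X_1X_1^*+\theta^2X_2X_2^*,\quad X_s=\sum_{i\geq0}\theta^i\lambda^{2i}\Gamma_s^{1/2}.
\end{equation}

By Lemma \ref{LemShift}(2), we have $0\leq\Gamma_s\leq2\Gamma$ for $s=1,2$, and so $\Vert\lambda^{2i}\Gamma_s^{1/2}\Vert\leq\sqrt2\,q^{2i}$. Thus $Y_\theta$ is a power series in $\theta$ with radius of convergence at least $q^{-2}$. By Proposition \ref{PropDifference}(3), the same is true of $N_\theta$. Hence \eqref{EqInverse} holds for all $0\leq\theta<q^{-2}$. For such $\theta$ we have $1\leq Y_\theta\leq c(\theta)^{-1}$, and therefore $N_\theta=(1+\theta)Y_\theta^{-1}\geq c(\theta)$.
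\end{proof}

\subsection{Recovering the counit}

\begin{lemma}\label{LemCounit}
The counit $\varepsilon$ is a weak* limit of states of the form $\phi_\theta(f^*\cdot f)$, with $\theta<q^{-2}$ and $f\in\A$.
\end{lemma}

\begin{proof}
Let $1<\theta<q^{-2}$ and $x_\theta=\theta+2+\theta^{-1}>4$. Write $x^{2k}=\sum_nc_{kn}U_{2n}(x)$. The coefficients are nonnegative, and evaluation at $x=2$ gives $\sum_nc_{kn}\leq4^k$. By Lemma \ref{LemShift}(3),(4), we have $\phi_\theta(\chi^k)=\sum_nc_{kn}\theta^n$. Since $\theta^n=(1-\theta^{-1})U_{2n}(\sqrt{x_\theta})+\theta^{-n-1}$, we get
$$\phi_\theta(\chi^k)=(1-\theta^{-1})x_\theta^k+O(4^k).$$
By \eqref{EqGreen}, $\phi_\theta((\chi^k)^*\chi^l)=\phi_\theta(\chi^{k+l})$. So the state $\omega=\phi_\theta((\chi^k)^*\cdot\chi^k)/\phi_\theta(\chi^{2k})$ satisfies
$$\omega(\chi)=\frac{\phi_\theta(\chi^{2k+1})}{\phi_\theta(\chi^{2k})}\longrightarrow x_\theta\qquad(k\to\infty).$$
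As $\theta\to q^{-2}$, the number $x_\theta$ tends to $\delta^2=\Vert t_1\Vert^2$. We therefore find states $\omega_n$ of the required form with $\omega_n(\chi)\to\delta^2$.

Let $\zeta_n$ be the GNS vector of $\omega_n$. Then
$$\big\Vert((u-1)\ot1_2)(t_1\ot\zeta_n)\big\Vert^2=2\delta^2-2\,{\rm Re}\,\omega_n(\chi)\longrightarrow0.$$
The tensor $t_1$ is non-degenerate, so $\Vert(x-\varepsilon(x))\zeta_n\Vert\to0$ for every coefficient $x$ of $u$. These coefficients span a self-adjoint space that generates $\A$. Hence $\omega_n\to\varepsilon$.
\end{proof}

\section{Lifting theorems}

\subsection{Quantum automorphism groups}

\begin{proof}[Proof of Theorem \ref{ThmA}]
First suppose that $\psi$ is a $\delta$-form with $\delta>2$. Fix a surjection $\sigma:C\to C(\G)$, where $C=C^*(\mathbb F_\infty)$, and let $I=\ker\sigma$. By (L1), it suffices to lift the identity of $C(\G)$ through $\sigma$.

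\vspace{0.2cm}

\noindent\textbf{Claim.} \textit{For $0\leq\theta<q^{-2}$, the ucp map $\Phi_{\theta u}=(\phi_\theta\ot\id)\Delta$ lifts through $\sigma$.}

\vspace{0.2cm}

\noindent\textit{Proof of the Claim.} Choose $r\in[\frac12,1)$ with $\theta<rq^{-2}$. Let $n_0$ be given by Proposition \ref{PropLocal} for $r$ and $c_0=c(\theta)/2$. Let $v\in\Lcal(V)\ot C$ be a real lift of $\theta u$, and let $(e_k)_k$ be an approximate unit of $I$ that is quasicentral in $C$ \cite{Ar77}. The elements
$$v_k=(1-e_k)^{1/2}\,v\,(1-e_k)^{1/2}$$
are again real lifts of $\theta u$.

In $C_\infty=\ell^\infty(\N,C)/c_0(\N,C)$, the class $s$ of $(1-e_k)_k$ commutes with $C$ and satisfies $sI=0$. The class of $(v_k)_k$ is $v_\infty=sv$. In an irreducible representation of $C^*(C,s)$, the element $s$ is a scalar in $[0,1]$. If this scalar is not zero, the representation kills $I$. In either case $v_\infty$ is sent to $\theta'(\id\ot\pi)(u)$, for some $\theta'\in[0,\theta]$ and some representation $\pi$ of $C(\G)$. In particular $\Vert v_\infty\Vert\leq\theta$.

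The restriction of $N_v$ to the levels $n\leq n_0$ is a finite self-adjoint matrix, whose entries are fixed polynomials in the coefficients of $v$. The function $c(\cdot)$ is decreasing. So Proposition \ref{PropFlat} shows that this matrix, evaluated at $v_\infty$, is at least $c(\theta)$. Consequently, for $k$ large, $\Vert v_k\Vert\leq rq^{-2}$ and $N_{v_k}\geq c(\theta)/2$ on the levels $n\leq n_0$. By Proposition \ref{PropLocal}, $\Phi_{v_k}$ extends to a ucp map $C(\G)\to C$. Clearly $\sigma\circ\Phi_{v_k}=\Phi_{\theta u}$. This proves the Claim.

\vspace{0.2cm}

\noindent\textit{End of the proof.} Let $\omega=\phi_\theta(f^*\cdot f)$ be a state as in Lemma \ref{LemCounit}. Since $\A$ is a Hopf algebra, there are finitely many $x_i,z_i\in\A$ with $f\ot1=\sum_i\Delta(x_i)(1\ot z_i)$. Then
$$(\omega\ot\id)\Delta(x)=\sum_{i,j}z_i^*\,\Phi_{\theta u}(x_i^*xx_j)\,z_j\qquad(x\in C(\G)).$$
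Replacing $\Phi_{\theta u}$ and the $z_i$ by lifts, we get a completely positive lift of $(\omega\ot\id)\Delta$. By Lemma \ref{LemCounit}, the identity $(\varepsilon\ot\id)\Delta$ is a point-norm limit of such maps. So it lifts, by (L2).

Next suppose that $\psi$ is a $\delta$-form with $\delta\leq2$. Then $\dim B\leq\delta^2\leq4$ and $\psi$ is a trace. In this case $\G$ is coamenable \cite{Ba99}, so $C(\G)$ is nuclear and has LP.

Finally, let $\psi$ be arbitrary. The intertwiner $\mu\mu^*$ is a scalar on each matrix block of $B$. Its eigenspaces give a decomposition $B=\bigoplus_iB_i$ in which the normalized restrictions $\psi_i$ of $\psi$ are $\delta_i$-forms. The algebra $C(\G)$ is the full free product of the $C(\Aut(B_i,\psi_i))$; see \cite{DFY14}. We conclude by (L3).
\end{proof}

\subsection{The other free quantum groups}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $\psi$ be the state on $M_N(\C)$ with $\psi(e_{lj})=(F^*F)_{lj}/{\rm Tr}(F^*F)$. Put $A=C(\Aut(M_N(\C),\psi))$, which has LP by Theorem \ref{ThmA}, and let $\rho:M_N(\C)\to M_N(A)$ be the universal action.

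\vspace{0.2cm}

\noindent$(1)$. The algebra $C(U_F^+)$ is universal for a unitary matrix $w$ such that $F\overline wF^{-1}$ is unitary. The map $e_{kl}\mapsto e_k\ot Fe_l$ is a multiple of a unitary ${\rm L}^2(M_N(\C),\psi)\to\C^N\ot\C^N$. It transforms $b\mapsto w(b\ot1)w^*$ into $w\ot F\overline wF^{-1}$. So, for a unitary $w$, the matrix $F\overline wF^{-1}$ is unitary if and only if $b\mapsto w(b\ot1)w^*$ defines a representation of $A$.

It follows that $M_N(C(U_F^+))$ is the universal C*-algebra generated by $M_N(A)$ and a unitary $w$ satisfying $w(b\ot1)w^*=\rho(b)$ for all $b\in M_N(\C)$. As in Ueda's description of HNN extensions \cite{Ue08}, comparing universal properties gives
$$M_{2N}(C(U_F^+))\simeq M_2(M_N(A))\underset{M_N(\C)\oplus M_N(\C)}{*}M_2(M_N(\C)).$$
Here $(b,b')$ is embedded as ${\rm diag}(\rho(b),b'\ot1)$ on the left and as ${\rm diag}(b,b')$ on the right. We conclude by (L1) and (L3).

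\vspace{0.2cm}

\noindent$(2)$. Let $w$ be the fundamental unitary of $O_F^+$. The $*$-algebra generated by its coefficients is graded by the parity of the degree. Its even part is the Hopf $*$-algebra of $\Aut(M_N(\C),\psi)$ \cite{Ba99,DV10}. For $x=x_0+x_1$ with $x_0$ even and $x_1$ odd, put
$$\alpha(x)=\begin{pmatrix}1&0\\0&w\end{pmatrix}\begin{pmatrix}1\ot x_0&1\ot x_1\\1\ot x_1&1\ot x_0\end{pmatrix}\begin{pmatrix}1&0\\0&w^*\end{pmatrix}.$$
This is a unital $*$-homomorphism, and all the entries of $\alpha(x)$ are even. So it extends to $\alpha:C(O_F^+)\to M_{2N}(A)$. To get a ucp left inverse, apply the canonical map $A\to C(O_F^+)$ entrywise, conjugate by ${\rm diag}(1,w^*)$, and compress by the unit vector $2^{-1/2}(e_1\oplus e_1)$. We conclude by (L1).

\vspace{0.2cm}

\noindent$(3)$. By definition, $C(\mathbb H\wr_*S_N^+)$ is universal for $C(S_N^+)$ and $N$ copies of $C(\mathbb H)$, the $i$-th of which commutes with $u_{i1},\dots,u_{iN}$. As observed in \cite{FT24}, it is therefore obtained from $C(S_N^+)$ by $N$ successive free products with $C(\mathbb H)\ot\C^N$, amalgamated over ${\rm span}_j\{u_{ij}\}\simeq\C^N$. Apply (L1) and (L3).
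\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Suppose the statement fails for some $N$ and $\epsilon$. Choose counterexamples $(p^{(n)}_{ij})$ in C*-algebras $C_n$, with $\eta=1/n$. Let $J\subset\prod_nC_n$ be the ideal of the sequences that tend to $0$ in norm, or in $2$-norm in the tracial case. Modulo $J$, the sequences $(p^{(n)}_{ij})_n$ form a magic unitary. This defines a $*$-homomorphism $C(S_N^+)\to\prod_nC_n/J$. By Theorem \ref{ThmA} it lifts to a sequence of ucp maps $\Psi_n:C(S_N^+)\to C_n$. Then $\Psi_n(u_{ij})-p^{(n)}_{ij}\to0$ for all $i,j$, a contradiction.
\end{proof}

\begin{remark}
The same argument gives the analogue of Theorem \ref{ThmC} for the defining relations of $\Aut(B,\psi)$, $O_F^+$ and $U_F^+$. The dilations obtained here are in general infinite dimensional, even when the given approximate solution consists of matrices. Our method therefore does not decide whether $C(S_N^+)$ is residually finite dimensional, as $\U(\C^N,\C^N)$ is.
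\end{remark}

\end{document}
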